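# The asymptotic closing lemma and the generic absence of historic wandering domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any point of a closed manifold can be put in the stable manifold of a hyperbolic periodic orbit by an arbitrarily $C^1$-small perturbation of a given diffeomorphism. Hence the stable manifolds of periodic orbits of a $C^1$-generic diffeomorphism are dense, as conjectured by Bonatti. In particular, historic wandering domains do not occur $C^1$-generically, in any dimension. For a $C^1$-generic surface diffeomorphism we also prove that the basins of hyperbolic attractors cover an open dense set.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$. "Generic" means belonging to a residual subset of $\mathrm{Diff}^1(M)$. A point is *historic* if its empirical measures do not converge.

Ruelle [Ru] and Takens [Ta] asked whether historic behaviour can be removed by discarding negligible sets of systems and of initial conditions. Building on [CV], Kiriki and Soma [KS] and Berger and Biebler [BB] showed that surface diffeomorphisms with historic wandering domains are dense in Newhouse domains. Barrientos [Ba] obtained locally dense examples in the $C^1$ topology for $d\ge3$; see also [KNS, ST, Yam]. All these results give dense sets of diffeomorphisms. We show that in the $C^1$ topology such sets are always meagre. The reason is a general perturbation lemma.

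**Theorem A (asymptotic closing lemma).** *Let $f\in\mathrm{Diff}^1(M)$ and $x\in M$. Every neighbourhood of $f$ contains a diffeomorphism for which $x$ lies in the stable manifold of a hyperbolic periodic orbit.*

**Corollary B.** *For generic $f$:*

1. *The stable manifolds of the hyperbolic periodic orbits have dense union, and so do the unstable manifolds.*
2. *No nonempty open set consists of historic points.*
3. *Every nonempty open set $D$ with $\operatorname{diam}f^n(D)\to0$ lies in the basin of a sink. In particular, there is no non-trivial contractive wandering domain.*

*Proof.* For an open set $V\neq\emptyset$, the condition that the stable manifold of some hyperbolic periodic orbit meets $V$ is open in $f$. It is dense by Theorem A. Using a countable base, and also $f^{-1}$, gives (1). Statement (2) follows. In (3), one point of $D$ lies in some $W^s(O)$, so all of $D$ does, and $O$ is a sink. ∎

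**Theorem C.** *For a generic diffeomorphism of a closed surface, the union of the basins of the hyperbolic attractors (sinks included) is open and dense.*

Generically, Lebesgue almost every point in the basin of a hyperbolic attractor has convergent empirical measures [Q]. So the historic set of a generic surface diffeomorphism lies in the union of a nowhere dense set and a null set.

**Previous results.** Theorem A answers the first part of Question 4.12 in Crovisier's memoir [C1]. Corollary B(1) is a conjecture of Bonatti (see [GYZ]). It was known away from homoclinic tangencies, by J. Yang [Y]. Crovisier and Pujals [CP] obtained dense basins of hyperbolic attractors away from both tangencies and heterodimensional cycles. Without such assumptions, Bonatti and Crovisier [BC] showed that generic points converge to quasi-attractors, which may contain no periodic orbit.

Theorem C is the topological form of Thom's conjecture on attractors, for $C^1$ surface diffeomorphisms. It was known when there are finitely many sinks, by Araujo [Ar]. It fails in dimension at least three [BLY]. It would also follow from Smale's conjecture on the $C^1$-density of hyperbolicity on surfaces, which we do not use.

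**Scope.** We do not exclude historic sets of positive measure and empty interior. Nor do we make the periodic orbit Hausdorff-close to all of $\omega(x)$, which is asked in the second part of Crovisier's question.

**Method.** Closing an orbit inside $\omega(x)$ may divert the orbit of $x$. We therefore construct periodic pseudo-orbits whose jumps are much smaller than the distances between their points. The orbit of $x$ then comes very close to a single strand before the closing perturbation affects it. There it can be steered into a contracting direction, and a version of Hayashi's argument realizes this steering while preserving the periodic orbit.

## 2. Known tools

Write $m(A)=\|A^{-1}\|^{-1}$. We use standard properties of dominated splittings, including the finest dominated splitting and adapted metrics [Go], together with the following results.

**(F1) Connecting lemma** [Ha, WX]. If $O$ is a hyperbolic periodic orbit and $\omega(x)\cap\overline{W^s(O)}$ contains a non-periodic point, an arbitrarily small perturbation puts $x$ in $W^s(O)$.

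**(F2) Franks' lemma** [Fr]. Let $(p_n)$ be a periodic orbit of $g$, and let the linear maps $B_n$ be $\varepsilon$-close to $Dg(p_n)$. There is a perturbation of size $O(\varepsilon)$, supported arbitrarily near the orbit, which equals $\exp_{p_{n+1}}\circ B_n\circ\exp_{p_n}^{-1}$ near each $p_n$.

**(F3) Liao's selecting lemma** [W, Proposition 3.7 and Lemma 3.8]. Let $T_\Lambda M=E\oplus F$ be a dominated splitting over a compact invariant set, with $\|Df|_E\|\le\lambda\, m(Df|_F)$ and $\lambda<1$. Put $\Pi_n(y)=\prod_{i<n}\|Df|_{E(f^iy)}\|$. Suppose that some point has $\Pi_n\ge1$ for all $n$, and that every compact invariant subset contains a point with $\Pi_n\le\lambda^n$ for all $n$. Then $\Lambda$ meets a homoclinic class.

**(F4)** [C2, Proposition 1.4]. An ergodic hyperbolic measure whose stable/unstable splitting is dominated is supported on a homoclinic class, and is a limit of periodic measures of that class. If all its exponents are positive, it is carried by a source.

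**(F5) Selgrade's theorem** [Se; CK, §5.2, applied to the suspension]. Consider a linear cocycle over a chain transitive homeomorphism of a compact metric space. If its projectivization maps a nonempty proper compact set into its interior, the cocycle has a dominated splitting.

**(F6)** [BGV]. Given $d,K,\varepsilon$, there are $\ell,k_0$ with the following property. A periodic cocycle in dimension $d$, with $\|A_n^{\pm1}\|\le K$ and period at least $k_0$, either has an $\ell$-dominated splitting or has an $\varepsilon$-perturbation whose eigenvalues at the period all have the same modulus.

## 3. Linear lemmas

The first lemma is a quantitative substitute for Pugh's lemma [Pu] on spreading a jump over many iterates. The normalization in its proof is an operator form of Forster's isotropic position [Fo].

**Lemma 1.** *Let $|\cdot|_0,\dots,|\cdot|_{N-1}$ be Euclidean norms on a space of dimension at most $d$. There are a Euclidean norm $\|\cdot\|$, depending continuously on these norms, and linear maps $S_0=0,S_1,\dots,S_N=I$ such that*
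$$\|S_nv\|^2+\|v-S_nv\|^2\le\|v\|^2,\qquad |(S_{n+1}-S_n)v|_n\le\frac dN\,r_n\|v\|,$$
*where $r_n=\min\{|v|_n:\|v\|=1\}$.*

*Proof.* Let $q$ be the dimension and $G_n$ the Gram matrix of $|\cdot|_n$. Minimize
$$\sum_{n<N}\log\operatorname{tr}(G_n^{-1}P)$$
over positive definite $P$ with $\det P=\det G_0$. This function is proper. It is strictly convex along each curve $P^{1/2}e^{tH}P^{1/2}$ with $H\ne0$ symmetric and traceless. So the minimizer $P$ is unique and depends continuously on the data. Let $\|\cdot\|$ be its norm; it does not depend on the basis.

Put $t_n=\operatorname{tr}(G_n^{-1}P)$. The Lagrange condition says that the operators
$$T_n=\frac{q}{Nt_n}G_n^{-1}P$$
sum to $I$. They are positive and self-adjoint for $P$. Thus $S_n=\sum_{i<n}T_i$ satisfies $0\le S_n\le I$, which gives the first inequality.

The largest eigenvalue of $G_n^{-1}P$ is $r_n^{-2}\le t_n$. Hence
$$|T_nv|_n^2\le (q/N)^2\,t_n^{-2}r_n^{-2}\|v\|^2\le(q/N)^2r_n^2\|v\|^2.\qquad∎$$

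Let $A_n$ be linear isomorphisms with $\|A_n^{\pm1}\|\le K$, and let $\varepsilon<1/(2K)$. An *$\varepsilon$-chain* is a sequence of nonzero vectors with $|w_{n+1}-A_nw_n|\le\varepsilon|w_n|$.

**Lemma 2.** *Put $\kappa=\varepsilon/(2K)$. Every $w_l\neq0$, $l\ge1$, is the end of an $\varepsilon$-chain with*
$$|w_0|\ge\frac{\kappa(1+\kappa)^{l-1}}{m(A_{l-1}\cdots A_0)}\,|w_l|.$$

*Proof.* Let $A$ be the product, and let $v$ be a unit vector most expanded by $A^{-1}$. For one choice of sign, $e=\pm\kappa|w_l|v$ satisfies $|A^{-1}(w_l+e)|\ge|A^{-1}e|$. Set $w_{l-1}=A_{l-1}^{-1}(w_l+e)$, and $w_n=(1+\kappa)A_n^{-1}w_{n+1}$ for $n<l-1$. Each error has size $\kappa|w_{n+1}|\le2\kappa K|w_n|$. ∎

**Lemma 3.** *Let $E$ be a continuous invariant bundle with no dominated splitting over $\Lambda=\omega(a)$, where $a\in\Lambda$. For every $\varepsilon>0$ and all large $L$, any line in $E(a)$ can be joined to any line in $E(f^La)$ by an $\varepsilon$-chain for $Df|_E$.*

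*Proof.* Fix a line $Y_0$ and a small $\alpha>0$. Let $Y_{n+1}$ be the closed $\alpha$-neighbourhood of $Df(Y_n)$ in $\mathbb PE(f^{n+1}a)$. Suppose that $Y_n$ is never the whole fibre.

Consider the compact space of pairs $(y,(Z_n)_{n\in\mathbb Z})$, where $y\in\Lambda$ and $Z_n\subset\mathbb PE(f^ny)$ is nonempty and compact. The shift acts on this space. Extend $(Y_n)$ arbitrarily to $n<0$, and let $X$ be the $\omega$-limit set of $(a,(Y_n))$. It is chain transitive and projects onto $\Lambda$.

At each point of $X$, the set $Z_1$ contains the $\alpha$-neighbourhood of $Df(Z_0)$, and some line is at distance at least $\alpha$ from $Df(Z_0)$. The sets $Z_0$ therefore form a proper compact subset of the projective bundle over $X$ which is mapped into its interior. By (F5), the pullback of $E$ has a dominated splitting. Domination is equivalent to a uniform exponential gap between singular values [BG], so $E$ has one too. This is a contradiction.

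Finally, doubling $\alpha$ gives the same conclusion, at the same time, for all initial lines near $Y_0$. Compactness makes $L$ independent of the initial line. ∎

For fixed $L$, the conclusion persists with $2\varepsilon$ for all nearby sequences of linear maps. If $\Lambda$ is minimal, $L$ can therefore be chosen independently of $a$.

## 4. Realizing a pseudo-orbit that converges to a periodic orbit

A *loop* is a sequence $O=(p_n)_{n\in\mathbb Z/k}$ of distinct points. Its *separations* are
$$s_n=\min_{j\ne n}\operatorname{dist}(p_n,p_j).$$

**Proposition 4.** *For each neighbourhood $\mathcal U$ of $f$ there are a neighbourhood $\mathcal V$ of $f$ and $\eta>0$ with the following property. Let $O=(p_n)$ be a periodic orbit of $g\in\mathcal V$, of period at least $1/\eta$, with all $s_n\le\eta$. Let $(z_t)_{t\ge0}$ be a sequence in $M\setminus O$ with $\operatorname{dist}(z_0,O)\ge\max s_n$. Suppose that for some $t_0$:*

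- *$z_{t+1}=g(z_t)$ for $t<t_0$ and for all large $t$;*
- *$\operatorname{dist}(z_t,p_t)\to0$;*
- *for $t\ge t_0$, $\operatorname{dist}(z_t,p_t)\le\eta s_t$ and $\operatorname{dist}(gz_t,z_{t+1})\le\eta\operatorname{dist}(z_t,p_t)$.*

*Then there is $h\in\mathcal U$, equal to $g$ near $O$, such that the $h$-orbit of $z_0$ converges to $O$.*

The essential point is that $\eta$ does not depend on $O$. The two rounds of shortcuts below follow Hayashi [Ha].

*Proof.* **Constants.** Choose $\Gamma\ge1$ and $\mathcal V$ as follows. Given finitely many small balls with disjoint $\Gamma$-dilates, and two points in each ball, there is a diffeomorphism $\varphi$ supported in the dilates which sends each first point to the second and satisfies $g\circ\varphi\in\mathcal U$ for all $g\in\mathcal V$.

For a bounded open subset of Euclidean $d$-space, let $\sigma$ denote the distance to its complement. A Whitney decomposition partitions the set into cells of diameter at most $\sigma/100$, so that each ball $B(u,\sigma(u)/2)$ meets at most $J=J(d)$ cells. Fix $N$ with
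$$\Gamma(2\Gamma+1)^{2J}\,d/N\le1/100.\tag{1}$$

Choose *base times* in $\mathbb Z/k$ with consecutive gaps between $N+1$ and $2N+2$. At a base time $a$, apply Lemma 1 to the norms $|Dg^n(p_a)\cdot|$, $0\le n<N$. The resulting norm is comparable to the Riemannian norm, with constants depending only on $N$ and $f$.

Work in exponential coordinates at $p_a$, and let $B_a$ be the open $\|\cdot\|$-ball of radius $\tau s_a$. For small $\tau=\tau(N,f)$, each *floor* $g^n(B_a)$, $0\le n\le N$, lies within $s_{a+n}/3$ of $p_{a+n}$. So all floors are disjoint, and they miss $z_0$. For small $\mathcal V$ and $\eta$,
$$\tfrac12|Dg^n(p_a)(u-v)|\le\operatorname{dist}(g^nu,g^nv)\le2|Dg^n(p_a)(u-v)|\tag{2}$$
for $u,v\in B_a$ and $n\le N$.

**Step 1: move the jumps to the bases.** From time $t_0$ on, follow $g$, and at each base time $t$ jump instantaneously to $z_t$. There are finitely many nontrivial jumps $u\to v$. They satisfy $\|u-v\|\le C\eta\|v\|$ and $\|v\|\le C\eta s_a$, with $C=C(N,f)$.

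Take a much later base time $t_1$, and put
$$Z=O\cup\{z_t:t\ge t_1\},\qquad\Omega=\bigcup_aB_a\setminus Z.$$
The sets $g^n(\Omega)$, $0\le n\le N$, miss $Z$. Define $\sigma$ on $\Omega$ using the norms $\|\cdot\|$. For small $\eta$ and large $t_1$, each jump satisfies $\|u-v\|\le\sigma(u)/100$.

Stop the path when it first reaches $Z$. Regard every visit to $\Omega$ as a jump, possibly trivial.

**Step 2: first shortcuts.** Follow the path. On arriving in a Whitney cell, jump directly to the endpoint of the last jump that starts in that cell, and continue from there. The resulting jumps $u_i\to v_i$ start in distinct cells and satisfy
$$\|u_i-v_i\|\le\sigma_i/40,\qquad\sigma_i=\sigma(u_i).$$

**Step 3: spread the jumps.** For $0\le n<N$ put
$$c_{i,n}=g^n\big(u_i+S_n(v_i-u_i)\big),\qquad c'_{i,n}=g^n\big(u_i+S_{n+1}(v_i-u_i)\big).$$
Replace $u_i\to v_i$ by the $N$ jumps $c_{i,n}\to c'_{i,n}$, each followed by an application of $g$. By (2) and Lemma 1, each new jump lies in the ball with centre $c_{i,n}$ and radius $(d/N)r_n\sigma_i$. The path visits $\bigcup_{n<N}g^n(\Omega)$ only at these jumps.

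**Step 4: merge balls.** In each floor, whenever two balls have intersecting $\Gamma$-dilates, replace them by the $(2\Gamma+1)$-dilate of the larger one. This dilate contains both. We claim that no ball is ever formed from more than $J$ original balls.

Consider a ball formed from at most $2J$ original balls, with centre $c_{i,n}$. By (1), its $\Gamma$-dilate has radius at most $r_n\sigma_i/100$. If $c_{j,n}$ is the centre of another constituent, (2) gives
$$\|u_i-u_j\|\le\sigma_i/50+(\sigma_i+\sigma_j)/40.$$
Since $\sigma$ is 1-Lipschitz, $\|u_i-u_j\|<\sigma_i/2$. So there are at most $J$ constituents, and the claim follows by induction. The same radius bound and (2) show that the final dilates lie in $g^n(\Omega)$.

**Step 5: second shortcuts.** Follow the path again. On arriving in a final ball, jump directly to the endpoint of the last jump in that ball. Each ball is now used at most once. Realize the remaining jumps by $\varphi$, and put $h=g\circ\varphi$. The $h$-orbit of $z_0$ reaches $Z$, and $h=g$ near $Z$. ∎

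## 5. Capturing an orbit

Let $\Lambda\subset\omega(x)$ be a compact invariant set without isolated points. Suppose it has a continuous invariant splitting $E^s\oplus E^c\oplus E^u$, with $E^c\ne0$, such that for some $\lambda<1$, pointwise,
$$\|Df|_{E^s}\|\le\lambda\min\{1,m(Df|_{E^c})\},\qquad m(Df|_{E^u})\ge\lambda^{-1}\max\{1,\|Df|_{E^c}\|\}.\tag{3}$$
Either or both of $E^s,E^u$ may be zero. We take the smooth metric to make the bundles almost orthogonal, so that $(|w^s|^2+|w^c|^2+|w^u|^2)^{1/2}$ is within a factor $2$ of $|w|$. Put $K=2\lambda^{-1}\max\|Df^{\pm1}\|$.

Extend the splitting continuously to a neighbourhood of $\Lambda$. For a nearby loop with small jumps, let $A_n$ be the block-diagonal part of the derivative at $0$ of $\exp_{p_{n+1}}^{-1}\circ f\circ\exp_{p_n}$. Write $A_n^L=A_{n+L-1}\cdots A_n$.

Call the loop *$(\varepsilon,L,\zeta)$-admissible* if it is $\zeta$-close to $\Lambda$ in the Hausdorff metric, and there are scales $0<R_n\le s_n$ and a set of *marked* times satisfying the following conditions.

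**(a)** $\operatorname{dist}(fp_n,p_{n+1})\le\zeta R_n$ at marked times, and $fp_n=p_{n+1}$ at all other times. Some marked time satisfies $\operatorname{dist}(p_n,\Lambda)\le\zeta R_n$.

**(b)** $K^{-1}\le R_{n+1}/R_n\le K$. If $E^u\ne0$, all times are marked and $R_{n+1}/R_n\le\lambda^{1/3}m(A_n|_{E^u})$.

**(c)** For every $n$, $\|A_n^L|_{E^s}\|\le R_{n+L}/(2R_n)$. Moreover, every nonzero $w_{n+L}\in E^c(p_{n+L})$ ends an $\varepsilon$-chain in $E^c$ with $|w_n|/R_n\ge2|w_{n+L}|/R_{n+L}$.

**(d)** For marked $n$, any line in $E^c(p_n)$ can be joined to any line in $E^c(p_{n+L})$ by an $\varepsilon$-chain.

Since $\Lambda$ has no isolated points, $k\to\infty$ and $\max s_n\to0$ as $\zeta\to0$.

**Proposition 5.** *Let $\mathcal U$ be a neighbourhood of $f$. There is $\varepsilon>0$ such that for every $L$ there is $\zeta>0$ with the following property. If an $(\varepsilon,L,\zeta)$-admissible loop exists, then for some $h\in\mathcal U$ the point $x$ lies in the stable manifold of a hyperbolic periodic orbit.*

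*If some $\varepsilon$-perturbation of $(A_n)$ has spectral radius less than one at the period, this orbit can be taken to be a sink.*

*Proof.* Take $\mathcal V,\eta$ from Proposition 4, and take $\varepsilon$ small compared with $\eta$ and the size of $\mathcal V$. Given $L$, choose successively a large integer $H$, a small $\theta>0$, and $\zeta\ll\theta$. Terms $o(1)$ refer to $\zeta\to0$.

Modify $f$ in the disjoint balls $B(p_n,\theta R_n)$, for marked $n$, so that the loop becomes a periodic orbit $O$ of a diffeomorphism $g_0$. By (a), $g_0\to f$ as $\zeta\to0$.

If $x\in\Lambda$, use (F2) to make $O$ hyperbolic, or a sink. Then conjugate by a diffeomorphism near the identity that sends a point of $O$ to $x$. From now on assume $x\notin\Lambda$.

**Entry.** Let $t_*$ be the first time at which $f^tx$ enters the closure of one of these balls. It exists by (a), because $\Lambda\subset\omega(x)$. For small $\zeta$ we have $t_*>H$. Up to time $t_*$ the orbit of $x$ is also a $g_0$-orbit, so it misses $O$. Reindex the loop so that the ball entered is centred at $p_{t_*}$.

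If $E^u=0$, put $t_0=t_*$. Otherwise put $t_0=t_*-H$. For $t_0\le t\le t_*$ define
$$w_t=\exp_{p_t}^{-1}(f^tx),\qquad \hat w_t=\frac{w_t}{\theta R_t}.$$
Then $|\hat w_{t_*}|\le1$, and (a) gives
$$\hat w_t=\frac{R_{t+1}}{R_t}A_t^{-1}\hat w_{t+1}+o(1).$$
By (b), $|\hat w_{t_0}|\le2K^{2H}$ and $|\hat w^u_{t_0}|\le2\lambda^{H/3}+o(1)$. If $E^u\ne0$, all times are marked, so the choice of $t_*$ gives $|\hat w_{t_0}|>1$. For large $H$ we get, in both cases,
$$|w_{t_0}^u|\le\varepsilon|w_{t_0}|.\tag{4}$$

**Steering.** Let $\ell\subset E^c(p_{t_0})$ be a line containing $w^c_{t_0}$. Construct an $\varepsilon$-chain $(u_t)$ backwards from a vector $u_{t_0+k}\in\ell$. First use (c) on $\lfloor k/L\rfloor-1$ blocks. Then use fewer than $L$ exact steps to reach time $t_0+L$. Finally use (d) to arrange $u_{t_0}\in\ell$. This gives
$$\frac{|u_t|}{R_t}\le C\,2^{-(t-t_0)/L}\,\frac{|u_{t_0}|}{R_{t_0}}\qquad(t_0\le t\le t_0+k),$$
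with $C=C(K,L)$. In particular, $|u_{t_0+k}|<|u_{t_0}|$.

Choose $k$-periodic block-diagonal maps $B_t$ which are $O(\varepsilon)$-close to $A_t$, equal $A_t$ on $E^s\oplus E^u$, and send $u_t$ to $u_{t+1}$. Multiply one of them by a scalar slightly less than one to make their product hyperbolic.

Let $w'_t$ be the $B$-orbit of $w^s_{t_0}+w^c_{t_0}$. By the preceding estimate and the first part of (c), $w'_t\to0$ and
$$|w'_t|\le C(K,L)K^{2H}\theta R_t\le\eta s_t,$$
provided $\theta$ is small enough.

**Realization.** Set $z_t=f^tx$ for $t\le t_0$, and $z_t=\exp_{p_t}w'_t$ for $t>t_0$. Apply (F2) to $g_0$ and $(B_t)$, with support missing $z_0,\dots,z_{t_0}$. This gives $g\in\mathcal V$.

The sequence $(z_t)$ is a $g$-orbit before $t_0$ and for all large $t$. In exponential coordinates, $g$ fixes the origin and has derivative $O(\varepsilon)$-close to $B_t$. Together with (4), this gives
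$$\operatorname{dist}(gz_t,z_{t+1})\le C'\varepsilon\operatorname{dist}(z_t,p_t)\qquad(t\ge t_0),$$
where $C'$ does not depend on $L$, $H$ or $\theta$. Since $C'\varepsilon\le\eta$, Proposition 4 applies.

For the last assertion, keep the sequence $(z_t)$ but apply (F2) with the contracting perturbation. The same error estimate holds. Once $z_t$ is close enough to the sink, continue along its true orbit, and apply Proposition 4. ∎

## 6. Proof of Theorem A

After a first perturbation, assume that all periodic orbits of $f$ are hyperbolic. Let $\Lambda\subset\omega(x)$ be a minimal set.

If $\Lambda$ is periodic, then either $x\in W^s(\Lambda)$, or $\omega(x)$ meets $W^s(\Lambda)\setminus\Lambda$ and (F1) applies. If $\Lambda$ is infinite and meets a homoclinic class, (F1) applies again. So assume that $\Lambda$ is infinite and meets no homoclinic class.

### 6.1. The splitting

Let $E_1\oplus\dots\oplus E_q$ be the finest dominated splitting over $\Lambda$. Let $j$ be the least index for which $E_{>j}$ is uniformly expanded or zero. By (F4), $j\ge1$. Put
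$$E^s=E_{<j},\qquad E^c=E_j,\qquad E^u=E_{>j}.$$

Suppose $E^s\neq0$, and use a metric adapted to $E^s\oplus F$, where $F=E^c\oplus E^u$. Since $F$ is not uniformly expanded, compactness gives a point at which all forward products of $m(Df|_F)$ are at most one. At this point $\Pi_n\le\lambda^n$, in the notation of (F3). If $E^s$ were not uniformly contracted, some point would have $\Pi_n\ge1$ for all $n$. As $\Lambda$ is minimal, (F3) would give a homoclinic class meeting $\Lambda$.

Thus $E^s$ is uniformly contracted, and an adapted metric gives (3). The bundle $E^c$ has no dominated splitting. By (F4), every ergodic measure on $\Lambda$ has a non-positive exponent in $E^c$.

Fix $\varepsilon$ from Proposition 5. It remains to find one $L$ for which admissible loops exist with $\zeta$ arbitrarily small.

### 6.2. The choice of $L$

Define
$$\nu(y,L)=\min_{0\le i\le j\le L}m\big(Df^{j-i}|_{E^c(f^iy)}\big)\le1.$$
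We claim that there are $C,\gamma>0$ such that, for all $y\in\Lambda$ and all $L$, every nonzero $w_L\in E^c(f^Ly)$ ends an $(\varepsilon/2)$-chain with
$$|w_0|\ge C^{-1}e^{2\gamma L}\,|w_L|/\nu(y,L).\tag{5}$$

Put $\kappa=\varepsilon/(4K)$ and $e^{4\gamma}=1+\kappa$. Choose $L_1$ with $\kappa(1+\kappa)^{L_1-1}\ge e^{3\gamma L_1}$. Since $m$ is supermultiplicative, the function $\psi=\log m(Df^{L_1}|_{E^c})$ has non-positive integral for every invariant measure on $\Lambda$. Hence its Birkhoff sums of length $l$ are at most $C+\gamma L_1l$, uniformly. Along one residue class modulo $L_1$, the sum is at most $C+\gamma l$.

Apply Lemma 2 successively to the corresponding blocks of length $L_1$. Over any segment of length $l$, this gives a backward gain of at least a constant times $e^{2\gamma l}$. Use this before and after the interval that defines $\nu$, and use Lemma 2 once on that interval. This proves (5).

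Decrease $\gamma$ so that $e^{2\gamma}\le\lambda^{-1}$. Fix $L$ so large that $C^{-1}e^{\gamma L}\ge4$, $\lambda^{L/2}\le1/4$, and Lemma 3 holds with $\varepsilon/2$ at every point of $\Lambda$.

### 6.3. A closest return

Given $\zeta$, choose $N\gg dK/\zeta$. At each $y\in\Lambda$, apply Lemma 1 to $E^c(y)$ with the norms $|Df^n\cdot|$, $0\le n<N$. Rescale the resulting continuous family of norms by a constant, so that $\|v\|\le|v|/8$. For every $n\in\mathbb Z$, put
$$r_n(y)=\min\{|Df^nv|:v\in E^c(y),\ \|v\|=1\}.$$
Let $C_N$ bound $r_0,\dots,r_N$ on $\Lambda$. Choose $T>N$ with $\lambda^T\le1/8$ and $C_Ne^{-\gamma(T-N)}\le1$. Extend the norm to $T_yM$ by
$$\|v\|_y^2=|Df^Tv^s|^2+\|v^c\|^2+|Df^{-T}v^u|^2.$$
Then $\|v\|_y\le|v|/4$.

For a large integer $\bar k$, minimize $\|\exp_y^{-1}(f^ky)\|_y$ over $y\in\Lambda$ and $1\le k\le\bar k$, among pairs at distance at most half the injectivity radius. Fix a minimizer $(y,k)$, and write
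$$y_n=f^ny,\qquad w=\exp_y^{-1}y_k,\qquad\rho=\|w\|_y.$$
Since $\Lambda$ is infinite and minimal, $\rho>0$, and $\rho\to0$ and $k\to\infty$ as $\bar k\to\infty$. All $O(\cdot)$ and $o(\cdot)$ terms below refer to this limit. The choice of $(y,k)$ gives
$$\operatorname{dist}(y_i,y_j)\ge4\rho\qquad(0<|i-j|\le k).\tag{6}$$

### 6.4. The scales and the loop

With $r_n=r_n(y)$, define
$$b_n=\begin{cases}r_n,&0\le n\le N,\\ \min\{r_n,e^{-\gamma}b_{n-1}\},&N<n\le T,\\ \min\{r_n,e^{-\gamma}b_{n+1}\},&-T\le n<0.\end{cases}$$
The choice of $T$ gives $b_n\le\min\{r_n,\lambda^{-(T-|n|)}\}$. Estimating the three components separately, we obtain
$$|Df^nv|\ge\tfrac12b_n\|v\|_y\qquad(|n|\le T).\tag{7}$$

Let $b_*=\min_{|n|\le T}b_n$. For $\pm n>T$, set
$$b_n=\max\{b_*,e^{-\gamma(|n|-T)}b_{\pm T}\}\le1.$$
The number $b_*$ is bounded below independently of $\bar k$. So we can fix $T'>T$, independently of $\bar k$, with $e^{-\gamma(T'-T)}\le\zeta b_*/100$. Then $b_n=b_*$ for $|n|\ge T'$.

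Extend $S_n$ by $0$ for $n<0$ and by $I$ for $n>N$. Put $\xi_n=w^s+(I-S_n)w^c$. By Lemma 1,
$$\|\xi_n\|_y^2+\|w-\xi_n\|_y^2\le\rho^2.\tag{8}$$
For $-k/2<n\le k/2$, define
$$R_n=\frac{b_n\rho}{20},\qquad p_n=\begin{cases}y_{n+k},&n<-T',\\ \exp_{y_n}(Df^n\xi_n),&|n|\le T',\\ y_n,&n>T'.\end{cases}$$
Extend periodically and mark all times. Since $\Lambda$ is minimal, these sets converge to $\Lambda$ in the Hausdorff metric.

### 6.5. Admissibility

**Separation.** We show that $\operatorname{dist}(p_n,p_l)\ge\max(R_n,R_l)$ for $n\ne l$. Up to symmetry there are three cases.

If $|n|,|l|\le T'$, the distance is bounded below independently of $\bar k$, because $\Lambda$ has no periodic point.

If $|n|,|l|>T$, the two points lie within $\rho+o(\rho)$ of distinct points among $y_1,\dots,y_{k-1}$. By (6), their distance is at least $\rho$.

Finally, let $|n|\le T$ and $|l|>T'$. Then $R_l\le R_n$, and $p_l=y_j$ with $T'<j<k-T'$. Suppose $\operatorname{dist}(p_n,y_j)<R_n$. Then $y_{j-n}=\exp_yv$, with $v=O(\rho)$ and $0<j-n<k$. Apply the minimality of $\rho$ to the two subsegments cut at time $j-n$. By continuity of the norms,
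$$\|v\|_y\ge\rho,\qquad\|w-v\|_y\ge\rho-o(\rho).$$
By (8), $\xi_n$ is within $\rho/\sqrt2$ of $0$ or of $w$. Thus $\|v-\xi_n\|_y\ge\rho/4$. Now (7) gives $\operatorname{dist}(p_n,y_j)\ge b_n\rho/8-o(\rho)>R_n$, a contradiction.

**Condition (a).** Up to $o(\rho)$, the jump at a time $0\le n<N$ is at most $K(d/N)r_n\rho$, and the jumps at times $T'$ and $-T'-1$ are at most $\lambda^{T'-T}\rho$. All other jumps are $o(\rho)$. Each is therefore at most $\zeta R_n$. Also $p_n\in\Lambda$ for $|n|>T'$.

**Conditions (b)–(d).** The definitions give
$$\frac{b_{n+1}}{b_n}\le e^\gamma\max\{1,\|Df|_{E^c(y_n)}\|\},\qquad\frac{b_{n+l}}{b_n}\ge e^{-\gamma l}\nu(y_n,l)\quad(l\ge0).\tag{9}$$
To see the second inequality, note that $b_n$ is nondecreasing for $n\le0$. For $n\ge0$, the number $b_{n+l}$ is at least either $e^{-\gamma l}b_n$, or $e^{-\gamma l}r_j$ for some $n\le j\le\min(n+l,T)$. In the latter case, use $r_j\ge m(Df^{j-n}|_{E^c(y_n)})\,r_n$ and $r_n\ge b_n$.

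For $|n|\le T'+L$, the segment $p_n,\dots,p_{n+L}$ is $o(1)$-close to $y_n,\dots,y_{n+L}$. Elsewhere it is an orbit segment in $\Lambda$ with constant scales, along which (9) is trivial.

Condition (b) now follows from (3) and (9). The central part of (c) follows from (5), (9) and the choice of $L$. Its stable part follows from $\|Df^L|_{E^s}\|\le\lambda^L\nu$. Condition (d) follows from Lemma 3.

So the loop is admissible for large $\bar k$, and Proposition 5 proves Theorem A. ∎

## 7. Sinks and the proof of Theorem C

For an invariant probability measure, write $\mathcal J(\mu)=\int\log|\det Df|\,d\mu$. Use the same notation for periodic orbits. The next result holds in every dimension.

**Proposition 6.** *Let $\Lambda\subset\omega(x)$ have no dominated splitting. Suppose that one of the following holds:*

1. *$\Lambda$ is the support of a non-atomic ergodic measure $\mu$ with $\mathcal J(\mu)\le0$;*
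2. *$\Lambda$ is an infinite homoclinic class, and is the Hausdorff limit of periodic orbits $O_j\subset\Lambda$ with $\limsup\mathcal J(O_j)\le0$.*

*Then an arbitrarily small perturbation puts $x$ in the basin of a sink.*

*Proof.* We use Proposition 5 with $E^c=T_\Lambda M$ and $R_n=s_n$.

First observe that (b) and (c) follow from (a) when $L$ is large and $\zeta$ is small. Indeed, the jumps at two points of the loop are at most $\zeta$ times the distance between these points. This gives (b). Pulling back the nearest neighbour of $p_{n+L}$ gives
$$s_{n+L}\ge\tfrac12m(A_n^L)s_n.$$
Lemma 2 then gives (c), as soon as $\kappa(1+\kappa)^{L-1}\ge4$.

Choose $a\in\Lambda$ with $\omega(a)=\Lambda$. By Lemma 3, we can fix a large $L$ and an open neighbourhood $U$ of $a$ such that (d) holds whenever $p_n\in U$ and $\zeta$ is small.

We claim that, for all $\zeta,\delta>0$, there are admissible loops along which the mean of $\log|\det A_n|$ is at most $2\delta$. In case 2, take $O_j$ and mark one visit to $U$. In case 1 we use a density argument in the spirit of Mañé [Ma].

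**Choosing a return in case 1.** Take $a$ to be $\mu$-typical. Then $\limsup_{r\to0}r^{-d}\mu(B(a,r))>0$. Moreover, for each $\delta>0$ there is $n_*$ such that $a$ is a $\mu$-density point of
$$G=\{y:\log|\det Df^n(y)|\le\delta n\text{ for all }n\ge n_*\}.$$
Let $0=n_0<\dots<n_{N-1}$ be visit times of $a$ to $U$, with $N\gg dK/\zeta$. Apply Lemma 1 to the norms $|Df^{n_i}(a)\cdot|$, and work in exponential coordinates at $a$.

Fix a constant $\Gamma$ that is large compared with the distortion between $\|\cdot\|$ and $|\cdot|$. The ratio $\mu(B(a,\Gamma r))/\mu(B(a,r))$ is bounded along a sequence $r\to0$, since otherwise $\mu(B(a,r))=o(r^d)$. Along this sequence, eventually
$$\mu\big(B(a,\Gamma r)\setminus G\big)<\mu(B(a,r)).$$
By Kac's tower decomposition, some first-return orbit segment from $\Lambda\cap B(a,r)$ to itself avoids $B(a,\Gamma r)\setminus G$, except possibly at its last point.

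Suppose an intermediate point of the segment is closer to one endpoint than $0.9$ times the $\|\cdot\|$-distance between the endpoints. Replace the segment by the subsegment between these two points, and repeat. The process terminates. The endpoint distances decrease geometrically, so the endpoints stay in $B(a,\Gamma r)$.

We obtain $y\in G\cap\Lambda$ and $k\ge1$ such that, with $w=f^ky-y$ and $\rho=\|w\|$, no intermediate point is closer than $0.9\rho$ to either endpoint. As $r\to0$, we have $y\to a$ and $k\to\infty$.

**The loop in case 1.** Put $p_0=f^ky$, and
$$p_n=\begin{cases}f^n\big(y+(I-S_i)w\big),&n_{i-1}<n\le n_i,\quad 1\le i<N,\\ f^ny,&n_{N-1}<n<k.\end{cases}$$
Mark the times $n_i$. Jumps occur only at these times, and have size at most $2K(d/N)r_i\rho$. The same bound holds for the distance from the last marked point to $\Lambda$.

Each point $y+(I-S_i)w$ is within $\rho/\sqrt2$ of an endpoint, so it is at distance at least $0.19\rho$ from every intermediate point. Hence $s_{n_i}\ge r_i\rho/10$ for small $r$, which gives (a). The loops converge to $\Lambda$ because $\omega(a)=\Lambda$. The Jacobian bound follows from $y\in G$. This proves the claim.

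**Making a sink.** Domination with fixed constants passes to Hausdorff limits. So, for any fixed $\ell$, these loops have no $\ell$-dominated splitting when $\zeta$ is small. Apply (F6) with $\varepsilon'\ll\varepsilon$. The resulting eigenvalues have a common modulus, at most $\exp\big(k\,O(\varepsilon'+\delta)\big)$. For small $\varepsilon'$ and $\delta$, multiplying each map by $1-\varepsilon/(4K)$ makes this modulus less than one. The last part of Proposition 5 applies. ∎

**Lemma 7.** *For a generic surface diffeomorphism, every transitive compact invariant set with a dominated splitting is hyperbolic.*

*Proof.* This is a standard consequence of [PS, Theorem B]. That theorem concerns a $C^2$ surface diffeomorphism and a dominated compact invariant subset of its nonwandering set whose periodic points are all hyperbolic saddles. Such a set is the union of a hyperbolic set and finitely many normally hyperbolic periodic circles with irrational rotation.

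Let $W$ be a finite union of closed balls from a countable base. Consider the open set of diffeomorphisms whose maximal invariant set in $W$ is dominated. Take a $C^2$-generic $g$ in this set. It is Kupka–Smale and has no such circles. Remove the basins of sinks and sources from the maximal invariant set, and call the remainder $X$.

By [PS], all invariant measures on $X$ are carried by a hyperbolic set of saddle type. So the dominated set $X$ is hyperbolic. Only finitely many sinks and sources have orbits in $W$, since otherwise these orbits would accumulate on $X$. For every $C^1$-nearby diffeomorphism, a transitive set in $W$ is either the continuation of one of these orbits or lies near $X$. It is therefore hyperbolic. Taking the intersection over $W$ proves the lemma. ∎

**Proof of Theorem C.** Fix a nonempty open set $V$. The condition that the basin of a hyperbolic attractor meets $V$ is open. It suffices to show that every generic $f$ can be approximated by diffeomorphisms satisfying it.

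By [BC], there is $x\in V$ such that $Q=\omega(x)$ is a chain recurrence class with a basis of trapping neighbourhoods. Also by [BC], $Q$ equals the homoclinic class of any periodic orbit that it contains.

For a trapping neighbourhood $W$,
$$\int_W|\det Df^n|\,d\mathrm{vol}\le\mathrm{vol}(W).$$
Jensen's inequality and time averaging give an invariant measure on $\overline W$ with $\mathcal J\le0$. Shrinking $W$ and taking an ergodic component gives an ergodic measure $\mu$ on $Q$ with $\mathcal J(\mu)\le0$.

If $\mu$ is non-atomic and its support has no dominated splitting, apply Proposition 6(1).

Otherwise its support is hyperbolic, by Lemma 7 or the Kupka–Smale property. By (F4), $Q$ contains periodic orbits $P_j$ with $\mathcal J(P_j)\to\mathcal J(\mu)$, and $Q$ is the homoclinic class of each of them. If $Q$ is hyperbolic, it is a hyperbolic attractor whose basin contains $x$.

If $Q$ is not hyperbolic, it is infinite and, by Lemma 7, has no dominated splitting. Horseshoes containing $P_j$ provide periodic orbits in $Q$ which are arbitrarily dense in $Q$ and spend almost all their time near $P_j$. Proposition 6(2) applies.

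Intersecting over a countable base of open sets $V$ completes the proof. ∎
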